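\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,vlined]{algorithm2e}

\newtheorem{fact}{Fact}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}

\title{Asymptotically Optimal Communication\\ for Fast Randomized Consensus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much communication $n$ synchronous nodes need to reach consensus quickly when an adaptive adversary may crash a constant fraction of them. For every running time $T$ from the optimal $\Theta(\sqrt{n/\log n})$ up to $n^{1-\gamma}$, where $\gamma>0$ is any constant, the answer is $\Theta(n^2/(T\log n))$, both in messages and in bits. In particular, time-optimal consensus costs $\Theta(n^{3/2}/\sqrt{\log n})$ bits.

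Only a linear lower bound was known. Our bound shows that the trade-off of Hajiaghayi, Kowalski and Olkowski (STOC 2022) is inherent, and our protocol removes its polylogarithmic overhead. The core of the protocol is a push-only rumor spreading process in which a node stays informed only if two random calls collide at it.
\end{abstract}

\section{Introduction}

In the \emph{consensus} problem, each of $n$ nodes starts with a bit, and all nodes that do not crash must decide on the same one of these bits. Deterministic protocols need $\Omega(t)$ synchronous rounds to tolerate $t$ crashes. Randomization helps even if the crashes are chosen by an \emph{adaptive} adversary who watches the execution. Bar-Joseph and Ben-Or~\cite{BB98} proved that for $t=\Theta(n)$ the optimal expected number of rounds is $\Theta(\sqrt{n/\log n})$.

Their protocol has every node call every other node in each round, which adds up to roughly $n^{5/2}$ bits. Slow protocols are far cheaper. With linear time, $n\,\mathrm{polylog}\,n$ bits suffice~\cite{CKS09,CKO23}, and with slightly superlinear time, $O(n)$ messages suffice~\cite{GMY95}. Against an adversary who fixes the crashes in advance, $O(n)$ messages and $O(\log n)$ rounds can be had together for $t<n/2$~\cite{GK10}. It has remained open whether speed against an adaptive adversary requires much communication.

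We show that it does, and we find the price up to a constant factor.

\subsection{The protocol of Hajiaghayi, Kowalski and Olkowski}

Kowalski and Mirek~\cite{KM19} replaced the all-to-all rounds of~\cite{BB98} by gossip. This lowers the number of messages to $n^{3/2}\,\mathrm{polylog}\,n$, but not the number of bits. Hajiaghayi, Kowalski and Olkowski~\cite{HKO22} count the votes with short messages. They obtain $O(\sqrt n\log^{5/2}n)$ rounds and $n^{3/2}\,\mathrm{polylog}\,n$ bits, and more generally $T$ rounds with $(n^2/T)\,\mathrm{polylog}\,n$ bits. They single out the communication complexity of fast consensus as an unresolved question, for which the best lower bound is $\Omega(1)$ bits per node.

In later work on omission failures~\cite{HKO24}, the same authors prove that a protocol which accesses its random sources $R\ge n$ times needs $\Omega(n^2/(R\log n))$ rounds. This is the earlier result closest to our lower bound. It does not bound communication, because a node can toss coins in every round, speak rarely, and convey the outcomes through its silence. The message lower bound of Dolev and Lenzen~\cite{DL13} concerns a different requirement, namely deciding within exactly $f+1$ rounds when $f$ nodes crash.

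\subsection{Our results}

Fix constants $0<\beta<1$ and $\gamma>0$, and let $t=\lfloor\beta n\rfloor$. There is a constant $C$ such that for
\[
 C\sqrt{n/\ln n}\le T\le n^{1-\gamma},
\]
the least expected communication of a consensus protocol with expected running time at most $T$ is
\[
 \Theta\Bigl(\frac{n^2}{T\ln n}\Bigr).
\]
The protocol (Theorem~\ref{thm:upper}) never errs and sends only one-bit messages. The lower bound (Theorem~\ref{thm:lower}) allows error probability $1/4$ and messages of any length. For general $t$ it reads $\Omega(t^2/(T\ln(2T)))$. At the fast end of the range, a constant number of calls per node and round is both necessary and sufficient.

The protocol resembles the approach of Doerr and Fouz~\cite{DF10} to rumor spreading. There, only informed nodes call, each node has a hard budget of random calls, and a node learns about the global state only from collisions, that is, from calls to nodes that were reached before. Our protocol shares these three features but has the opposite feedback: collisions keep our rumor alive. (We do not need their cyclic order of the nodes.)

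Each feature has a purpose. Collisions give the rumor a critical size, below which it dies and above which it takes over, so no votes need to be counted. The budget limits the effect of a crash to $O(1)$ nodes. Finally, since only informed nodes call, a crash can only shrink the rumor. To keep a group of $m$ nodes undecided, the adversary must therefore hold the rumor about $\sqrt{m\ln m}$ above its critical size, and it must crash about that many nodes per round to cancel the growth.

In the lower bound, the randomness of a protocol is charged to its calls. A round with $\mu$ expected callers fluctuates like $O(\mu)$ coins, however many coins the nodes toss. We show that the adversary can control such a round with about $\sqrt{\mu\ln T}$ crashes.

\subsection{Disclaimers}

\textbf{Borrowed techniques:}
That crashes can be made to bias a coin in only one direction is an insight of~\cite{BB98}. Agreement by unstable random dynamics is known from work such as~\cite{DGMSS11}. Our recursion over halves is that of~\cite{BGP92,CW92}, and expanders are used in similar ways in~\cite{CKS09,CKO23,MR21}. The lower bound combines the coin-hiding argument of~\cite{Asp98,BB98,HKO24} with a synchronous bivalency argument as in~\cite{AT99}. The new step is to hide calls rather than coins, using a concentration bound whose variance is the expected number of callers.

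\medskip\noindent
\textbf{Other parameter ranges:}
For $t=n-o(n)$, and for $T=n^{1-o(1)}$, we do not obtain the exact order. There, our lower bound and the linear one match~\cite{HKO22} up to polylogarithmic factors. We have not optimized any constants.

\section{The Collision Protocol}

The nodes $V=\{1,\dots,n\}$ form a complete network. In each round, every live node tosses private coins and composes messages, which we also refer to as \emph{calls}. The adversary sees everything that has happened so far. It may then crash some nodes, at most $t<n$ in total, and choose which of their messages of this round are delivered. All other messages are delivered. A crashed node does nothing further. A node is \emph{live} until it crashes, and it \emph{survives} if it never crashes. All survivors must decide on the same bit, and this bit must be the input of some node.

For the protocol, let $t\le(1-\eps)n$ for a constant $0<\eps<1$, and let $n$ be large. Hidden constants may depend on $\eps$. Put
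\[
 d=\lceil 200/\eps^2\rceil,\qquad \kappa=\frac1{8d^2},\qquad \sigma=\frac\kappa6,\qquad \delta=\frac\sigma4 .
\]
The protocol works on \emph{groups} of nodes. On each group we fix a $D$-regular graph whose nontrivial eigenvalues are at most $\delta^{3/2}D$ in absolute value. Such graphs exist for a constant $D$ and all large group sizes~\cite{Alon21}. An \emph{exchange} is a round in which specified nodes of the group send a bit to all their neighbors in this graph.

Algorithm~\ref{alg:collide} is the randomized core. It uses a small constant $c>0$ that is fixed in the analysis. Each of its \emph{steps} takes two rounds, one per color, and all random choices of a step are made at its beginning.

\begin{algorithm}[ht]
\caption{$\mathrm{Collide}(G)$, for a group of $m$ nodes that each hold a bit}\label{alg:collide}
all nodes exchange their bits; a node is \emph{free} if it holds or receives a $0$\;
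the nodes holding $1$ are \emph{informed}\;
let $w=c\sqrt{(\ln m)/m}$ and $r=\lceil(2d+5)/w\rceil$\;
\For{$r$ steps}{
 each informed node makes $d$ red and $d$ blue calls to independent uniform nodes of $G$\;
 each node \emph{drops out} of this step independently with probability $\eps/32$\;
 the informed nodes are now exactly those that received both colors and did not drop out\;
}
a node's new bit is $0$ if it is free and not informed, and $1$ otherwise\;
\end{algorithm}

Algorithm~\ref{alg:agree} applies the core to groups of size about $k$, one after the other. The parameter $k$ governs the trade-off. \emph{Taking the majority} means adopting the bit received more often, and keeping one's own bit in case of a tie. Both algorithms have a fixed schedule, so all nodes know when each invocation starts and ends.

\begin{algorithm}[ht]
\caption{$\mathrm{Agree}(G)$}\label{alg:agree}
\lIf{$|G|<2k$}{run $\mathrm{Collide}(G)$ and return}
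split $G$ into halves $G_1,G_2$ whose sizes differ by at most one\;
\For{$K=G_1,G_2$}{
 (1) all nodes of $G$ exchange their bits and take the majority\;
 (2) they exchange again; a node is \emph{firm} if it receives the opposite bit at most $\sigma D$ times\;
 (3) the nodes of $K$ run $\mathrm{Agree}(K)$ on copies of their bits\;
 (4) they send the results in an exchange in $G$; nodes that are not firm take the majority\;
}
\end{algorithm}

The \emph{collision protocol} runs $\mathrm{Agree}(V)$ and then the following final stage.
\begin{enumerate}
\item[(F1)] All nodes perform lines (1) and (2) in $V$. Each firm node is \emph{certified} for its bit.
\item[(F2)] For each $v\in\{0,1\}$, the following exchange is repeated $\lceil\log_2 n\rceil+1$ times. The nodes certified for $v$ send $v$. Afterwards, the nodes certified for $v$ are exactly those that received it more than $2\delta D$ times.
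\item[(F3)] A node certified for $v$ decides $v$. Every other node orders $V$ uniformly at random. For $j=0,\dots,\lceil\log_2n\rceil$ it asks the first $\min\{2^j,n\}$ nodes in its order, and certified nodes answer with their decision. At the first answer, it stops and decides on that answer.
\item[(F4)] Each undecided node asks all nodes once more. Decided nodes answer with their decision and halt. An undecided node takes the answer, if there is one, as its bit. The undecided nodes then run $n+1$ further rounds, in which a node sends $1$ to everyone, once, as soon as it holds $1$, and the recipients switch to $1$. Finally they decide on their bits.
\end{enumerate}

\subsection{Running Time and Number of Calls}

We first analyze the collision protocol. We then show that no protocol has a better trade-off.

\subsubsection{Upper Bound}

\begin{theorem}\label{thm:upper}
Let $t\le(1-\eps)n$ and $(\ln n)^{50}\le k\le n$. The collision protocol solves consensus in every execution. With probability at least $1-n^{-3}$, and also in expectation, it uses
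\[
 O\Bigl(\frac{n}{\sqrt{k\ln k}}\Bigr)\text{ rounds}\qquad\text{and}\qquad
 O\Bigl(n\sqrt{\frac{k}{\ln k}}\Bigr)\text{ one-bit messages.}
\]
\end{theorem}

The choice $k=n$ gives the optimal running time.

\begin{corollary}
For $t\le(1-\eps)n$, consensus can be solved with $O(\sqrt{n/\ln n})$ rounds and $O(n^{3/2}/\sqrt{\ln n})$ bits in expectation.
\end{corollary}

The product of the two bounds in Theorem~\ref{thm:upper} is $O(n^2/\ln k)$. Given $T\le n^{1-\gamma}$, take the least $k$ for which the time bound is at most $T$. Then $\ln k=\Theta(\ln n)$, and we obtain the whole trade-off.

\begin{corollary}\label{cor:upper}
For constants $\eps,\gamma>0$ there is a $C$ such that, for $t\le(1-\eps)n$ and $C\sqrt{n/\ln n}\le T\le n^{1-\gamma}$, consensus can be solved with $T$ rounds and $O(n^2/(T\ln n))$ bits in expectation.
\end{corollary}

The proof uses two standard facts.

\begin{fact}\label{fact:exp}
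Let $S$ be a subset of a group of size $m$. All but $\delta|S|$ nodes of the group have between $(|S|/m-\delta)D$ and $(|S|/m+\delta)D$ neighbors in $S$.
\end{fact}

Indeed, if $f(u)$ is the fraction of the neighbors of $u$ that lie in $S$, the eigenvalue bound gives $\sum_u(f(u)-|S|/m)^2\le\delta^3|S|$. To bound from above how often nodes receive a bit, we apply Fact~\ref{fact:exp} to all senders of that bit. To bound it from below, we apply it to senders that are still live after the round.

\begin{fact}[\cite{McD89,Fel68}]\label{fact:prob}
(i) If $Z$ is a function of $N$ independent variables, each of which affects it by at most $b$, then $\E\, e^{\theta(Z-\E Z)}\le e^{\theta^2Nb^2/8}$ for all real $\theta$.
(ii) For fixed $0<p<1$, large $N$ and $1\le u\le\ln N$, a binomial variable with parameters $N,p$ is at least $u$ standard deviations below its mean with probability at least $e^{-O(u^2)}$.
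\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Call a group $G$ \emph{good} if at least $\eps|G|$ of its nodes survive. Say that $G$ is \emph{$\alpha$-close to $v$} if at most $\alpha|G|$ of its live nodes hold $1-v$. We show that, with high probability, every invocation of Collide or Agree on a good group has the following properties.
\begin{enumerate}
\item[(A)] The group ends $\eps/8$-close to some bit.
\item[(B)] If it starts $\kappa$-close to $v$, then it ends $\eps/8$-close to $v$.
\end{enumerate}
We treat the core, the recursion and the final stage in turn.

\medskip\noindent\textbf{Part 1: the core.}
Consider an invocation of Collide on $m$ nodes, conditioned on the execution before it. At the start of a step, let $\ell m$ nodes be live and let $xm$ of them be informed. Let $\ell'$ and $x'$ be the values after the step. We may end the analysis as soon as $\ell<\eps$, because the group is then not good.

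Let $\tilde xm$ be the number of nodes that would be informed after the step if no node crashed during it. A crash removes one node and at most $2d$ calls, so
\begin{equation}\label{eq:crash}
 \tilde x-(2d+1)(\ell-\ell')\le x'\le\tilde x .
\end{equation}
Put $a=-dm\ln(1-1/m)\in[d,2d]$ and $p=1-\eps/32$. Given the past, the mean of $\tilde x$ is
\[
 g_\ell(x)=p\,\ell\,(1-e^{-ax})^2 .
\]
At most $(2d+1)m$ independent choices determine $\tilde x$, and each affects it by at most $1/m$. By Fact~\ref{fact:prob}(i), it exceeds its mean by $y$ with probability $e^{-\Omega(y^2m)}$.

\emph{Two absorbing states.}
Call the state \emph{low} if $x\le1/(2a^2)$, \emph{high} if $x\ge\ell-\eps/8$, and \emph{open} otherwise. In a low state, $g_\ell(x)\le a^2x^2\le 1/(4a^2)$. So the next state is low with probability $1-e^{-\Omega(m)}$.

Now let $S$ be a set of at least $\eps m/2$ informed nodes and $U$ a set of at least $\eps m/32$ nodes. The probability that no red call from $S$ goes to $U$ is at most $e^{-d\eps^2m/64}\le e^{-3m}$, and likewise for blue. There are at most $4^m$ pairs $(S,U)$. Also, with probability $1-e^{-\Omega(m)}$, at most $\eps m/16$ nodes drop out. Hence, with probability $1-e^{-\Omega(m)}$, whatever the adversary does,
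\begin{equation}\label{eq:high}
 \text{if at least $\eps m/2$ informed nodes stay live during the step, the next state is high.}
\end{equation}
In a good group this applies to every high state. Thus low and high states persist.

\emph{The drift in open states.}
If $1/(2a)\le x\le\eps/16$, then $g_\ell(x)\ge p\eps(1-e^{-1/2})^2\ge\eps/8$. If $x>\eps/16$, then $g_\ell(x)\ge\ell-\eps/32-2e^{-a\eps/16}\ge\ell-\eps/16$. Therefore
\begin{equation}\label{eq:big}
 g_\ell(x)-x\ge\eps/16\qquad\text{in open states with }x\ge1/(2a).
\end{equation}
Since $g_\ell(x)<x$ at $x=1/(2a^2)$, the function $g_\ell$ has a fixed point $z=z_\ell$ between $1/(2a^2)$ and $1/(2a)$. The function $g_\ell(x)/x^{3/2}$ increases on $(0,1/(2a)]$, because its logarithmic derivative is $\frac1x\bigl(\frac{2ax}{e^{ax}-1}-\frac32\bigr)>0$ there. Comparing $g_\ell(x)$ with $x^{3/2}/z^{1/2}$ gives
\begin{align}
 g_\ell(x)-x&\ge x\bigl(\sqrt{x/z}-1\bigr)\ge\frac{x-z}2 &&\text{for } z\le x\le\frac1{2a},\label{eq:up}\\
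 x-g_\ell(x)&\ge x\bigl(1-\sqrt{x/z}\bigr)\ge\frac{z-x}{2a} &&\text{for }\frac1{2a^2}\le x\le z.\label{eq:down}
\end{align}

\emph{Below the fixed point, the rumor cannot be saved.}
Suppose that $x\le z-y$ for some $y\ge w$, where $z$ is the fixed point for the current or an earlier value of $\ell$. Keep this $z$ fixed. Later crashes only decrease $g_\ell$, and $x'\le\tilde x$. So by~\eqref{eq:down}, until the state is low, each step multiplies the gap $z-x$ by at least $1+1/(4a)$, unless $\tilde x$ exceeds its mean by $y/(4a)$. The gap cannot exceed $1$. Hence, for some $h=O(\ln m)$,
\begin{equation}\label{eq:descent}
 \text{the state is low within $h$ steps, except with probability } h\,e^{-\Omega(y^2m)}.
\end{equation}
For $y=w$ this exceptional probability is $o(1)$.

\emph{Slow steps are rare.}
Call a step \emph{slow} if its state is open and $g_\ell(x)-x<w$. By~\eqref{eq:big} and~\eqref{eq:up}, a slow step has $x<z+2w$, and so $g_\ell(x)<z+3w$. Without crashes, the number of live nodes that receive both colors has mean $g_\ell(x)m/p$. By Fact~\ref{fact:prob}(i), with probability at least $1/2$ it is at most $N=\lfloor(z+4w)m/p\rfloor=\Theta(m)$.

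In that case, $\tilde xm$ is dominated by a binomial variable with parameters $N,p$, whose mean is at most $(z+4w)m$. A deviation of $5wm$ amounts to $\Theta(c\sqrt{\ln m})$ standard deviations. By Fact~\ref{fact:prob}(ii), we can fix $c$ so small that $\tilde x\le z-w$ then has probability at least $m^{-1/20}$.

Together with~\eqref{eq:descent}, every slow step leads to a low state within $h+1$ steps with conditional probability at least $m^{-1/20}/4$. Apply this to a greedily chosen sequence of slow steps that are at least $h+1$ steps apart. Except with probability $\exp(-\Omega(m^{1/20}/\ln m))$, at most $m^{1/10}$ slow steps precede the first low state.

\emph{The adversary runs out of crashes.}
Suppose that the state is still open after each of the $r$ steps. By~\eqref{eq:descent} with $y=m^{-1/5}$, we may assume that $x>z_\ell-m^{-1/5}$ in each of the first $r-h$ steps. Since $g_\ell$ is $2a$-Lipschitz, these steps have $g_\ell(x)-x\ge-2am^{-1/5}$. Summing over them gives
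\[
 \sum\bigl(g_\ell(x)-x\bigr)\ge(r-h-m^{1/10})\,w-2am^{-1/10}\ge2d+5-o(1).
\]
Applying Fact~\ref{fact:prob}(i) step by step shows that $\sum(\tilde x-g_\ell(x))\ge-1$, except with probability $e^{-\Omega(m/r)}$. Thus $\sum(\tilde x-x)\ge2d+4-o(1)$. But~\eqref{eq:crash} telescopes to $\sum(\tilde x-x)\le1+(2d+1)$, a contradiction.

All exceptional events above have total probability at most $\exp(-m^{1/25})$. Outside them, a good group ends in a low or a high state. If the state is high, all but $\eps m/8$ live nodes output $1$. If it is low, then by~\eqref{eq:high} fewer than $\eps m/2$ survivors started with $1$. So at least $\eps m/2$ survivors sent $0$ in the opening exchange, and by Fact~\ref{fact:exp} all but $\delta m$ live nodes are free. At most $(\delta+1/(2a^2))m\le\eps m/8$ nodes then output $1$. This proves (A). A start that is $\kappa$-close to $0$ is low, and one that is $\kappa$-close to $1$ is high. This proves (B).

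Each invocation has $m\ge k\ge(\ln n)^{50}$. By a union bound, all invocations of Collide on good groups satisfy (A) and (B) with probability $1-n^{-\omega(1)}$.

\medskip\noindent\textbf{Part 2: the recursion.}
Assume this event. We prove (A) and (B) for $\mathrm{Agree}(G)$ by induction on $m=|G|$, for good $G$ with $m\ge 2k$. By Fact~\ref{fact:exp}, if the surviving senders of $v$ in an exchange outnumber all senders of $1-v$ by $\eps m/4$, then all but $2\delta m$ live nodes see a majority for $v$.

First suppose that an iteration of the loop starts $\eps/8$-close to $v$. After line (1), at most $2\delta m=\sigma m/2$ live nodes hold $1-v$. In line (2), all but $\delta m$ nodes receive $1-v$ at most $(\sigma/2+\delta)D\le\sigma D$ times. So all but $3\delta m$ live nodes hold $v$ and are firm. The iteration thus ends $3\delta$-close to $v$, whatever happens in $K$. As $3\delta\le\kappa\le\eps/8$, this proves (B).

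At least one half $K$ of $G$ is good, and $|K|\ge m/3$. By induction, line (3) leaves the copies in $K$ $\eps/8$-close to some bit $u$. We claim that more than $2\sigma m$ live nodes of $G$ held $u$ after line (2). Otherwise, since $2\sigma m\le\kappa|K|$, the group $K$ started $\kappa$-close to $1-u$. By (B) it would end $\eps/8$-close to both bits, which is impossible for a good group.

By the claim and Fact~\ref{fact:exp}, at most $\delta m$ nodes hold $1-u$ and are firm. In line (4), the surviving senders of $u$ outnumber the senders of $1-u$ by at least $3\eps|K|/4\ge\eps m/4$. So this iteration ends $3\delta$-close to $u$. A later iteration preserves this, as shown above. This proves (A).

\medskip\noindent\textbf{Part 3: the final stage.}
We first prove correctness, with no assumption on the coins. If all inputs equal $v$, then no node ever holds $1-v$ or is certified for it. For Collide, note that nobody is informed if $v=0$ and nobody is free if $v=1$. So every decision is an input.

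For some bit $u$, at least $\eps n/2>2\sigma n$ survivors send $u$ in the second exchange of (F1). Hence at most $\delta n$ nodes become certified for $1-u$. By Fact~\ref{fact:exp}, each exchange of (F2) for $1-u$ multiplies their number by at most $\delta\le1/2$, so none remains. Thus all decisions in (F3) equal $u$.

In the last $n+1$ rounds of (F4), each node sends in at most one round, so some round is silent. At that time either no live participant holds $1$, or some participant has sent $1$ to everyone. Nothing changes afterwards, so the participants agree. If a node that decided in (F3) survives, then all participants begin these rounds with $u$ and decide $u$. Hence all survivors agree.

We turn to the cost. The group $V$ is good, so with probability $1-n^{-\omega(1)}$ it enters the final stage $\eps/8$-close to some $v$. As in Part~2, all but $3\delta n$ survivors are certified for $v$ after (F1). By Fact~\ref{fact:exp} this remains true throughout (F2), since $\eps-4\delta>2\delta$. So the set $Y$ of certified survivors has size at least $\eps n/2$. Every live node then decides in (F3), and no message is sent in (F4).

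For a fixed set $Y$ of this size, the position of its first member in a random order is dominated by a geometric variable with success probability $\eps/2$. By the Chernoff bound, $n$ independent such positions sum to more than $64n/\eps$ with probability at most $e^{-3n}$. A union bound covers all $2^n$ choices of $Y$. The number of requests of a node is at most four times its position, so (F3) uses $O(n)$ messages.

There are at most $n/k$ invocations of Collide. Each takes $O(\sqrt{k/\ln k})$ rounds with $O(k)$ messages per round. The exchanges of Agree and the stages (F1) to (F3) take $O(n/k+\ln n)$ rounds and $O(n\ln n)$ messages, which is of lower order. Every message is a single bit, as its purpose is determined by the round number. This gives the stated bounds with probability at least $1-n^{-3}$. Every execution takes $O(n)$ rounds and $O(n^2)$ messages, so they also hold in expectation.
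\end{proof}

\subsubsection{Lower Bound}

The following bound applies to all protocols.

\begin{theorem}\label{thm:lower}
Let $t<n$, $T\ge1$ and $\Lambda=\ln(100T)$, and assume $T\Lambda\le10^{-5}t$. Consider a protocol in which every live node outputs a bit after $T$ rounds. Suppose that it solves consensus with probability at least $3/4$, for every input and every adversary that crashes at most $t$ nodes. Then, for some input and adversary, its expected number of messages is at least
\[
 10^{-5}\,\frac{t^2}{T\Lambda}.
\]
This holds even if all messages that a node sends in one round count as one, and those of the round in which it crashes are not counted.
\end{theorem}

A protocol that is always correct and has expected running time at most $T$ can be cut off after $\lceil4T\rceil$ rounds, with undecided nodes outputting $0$. It then errs with probability at most $1/4$. This gives the converse of Corollary~\ref{cor:upper}.

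\begin{corollary}
For $t=\Omega(n)$ and $T\le n^{1-\gamma}$, every consensus protocol with expected running time at most $T$ sends $\Omega(n^2/(T\ln n))$ messages in expectation, for some input and adversary.
\end{corollary}

We need a concentration bound for random vectors whose coordinates mostly take a default value $\bot$. Put $\eta=e^{-\Lambda}=1/(100T)$.

\begin{fact}\label{fact:sparse}
Let $x$ be a finite vector of independent discrete random variables, and let $\mu=\sum_i\Pr(x_i\ne\bot)$. If two sets $A,B$ of outcomes both have probability greater than $\eta$, then some element of $A$ and some element of $B$ differ in at most $4\sqrt{\Lambda(\mu+\Lambda)}$ coordinates.
\end{fact}

\begin{proof}
Let $f(x)$ be the Hamming distance from $x$ to $A$. Given $x_1,\dots,x_{i-1}$, let $\phi(y)$ be the mean of $f$ over the later coordinates when $x_i=y$. Any two values of $\phi$ differ by at most $1$. So the martingale difference $\phi(x_i)-\E\phi(x_i)$ is at most $1$ in absolute value. Its variance is at most $\E(\phi(x_i)-\phi(\bot))^2\le\Pr(x_i\ne\bot)$.

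Since $e^y\le1+y+y^2$ for $|y|\le1$, it follows that $\E\, e^{\theta(f-\E f)}\le e^{\theta^2\mu}$ for $|\theta|\le1$. Take $\theta=\pm\sqrt{\Lambda/(\mu+\Lambda)}$ and $b=2\sqrt{\Lambda(\mu+\Lambda)}$. By Markov's inequality, each of the events $f\le\E f-b$ and $f\ge\E f+b$ has probability at most $e^{\Lambda-2\Lambda}=\eta$. As $f$ vanishes on $A$, the first bound gives $\E f<b$. The second then gives an element of $B$ with $f<2b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose that the expected number of messages is always less than $M=10^{-5}t^2/(T\Lambda)$. Our adversaries are deterministic and look only at the \emph{record}, which consists of the inputs, the composed messages and their own past moves. They ignore the coins.

The \emph{history} of a node consists of its input and the messages it has composed and received in each round. A given record occurs exactly if, for each node, the coins of that node make it compose the recorded messages on receiving the recorded messages. Conditioned on the record, the coins of different nodes are therefore independent, and the distribution of a node's coins depends only on its history. We extend the protocol arbitrarily to sequences of received messages on which it is undefined.

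A \emph{configuration} $s$ after round $r$ lists the live nodes and their histories, and nothing else. Let $s-j$ be $s$ with node $j$ removed. For $r<T$, let $x_i$ be the collection of messages that node $i$ composes in the next round, with $x_i=\bot$ if there are none. The $x_i$ are independent, with distributions determined by the respective histories. We consider only outcomes of positive probability. Put
\[
 \mu(s)=\sum_i\Pr(x_i\ne\bot),\qquad \rho(s)=4\sqrt{\Lambda(\mu(s)+\Lambda)} .
\]
Let $s[x,F]$ be the next configuration if the nodes in $F$ crash and none of their messages is delivered. It depends only on $s$, $F$ and the coordinates of $x$ outside $F$.

We color all configurations with $0$ and $1$ by backward induction, regardless of how many nodes are live. After round $T$, the color is $1$ if the lowest-numbered live node outputs $1$ with probability greater than $1/2$. Otherwise, or if no node is live, it is $0$. For an earlier configuration $s$, let $A_v$ be the set of outcomes $x$ such that no $F$ with $|F|\le\rho(s)$ gives $s[x,F]$ the color $v$.

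The sets $A_0$ and $A_1$ cannot both have probability greater than $\eta$. If they did, Fact~\ref{fact:sparse} would give $x\in A_0$ and $y\in A_1$ that agree outside a set $F$ with $|F|\le\rho(s)$, and $s[x,F]=s[y,F]$ would have neither color. We give $s$ a color $v$ with $\Pr(A_v)\le\eta$. So, with probability at least $1-\eta$, the adversary can preserve the color for one round with at most $\rho(s)$ crashes.

Call $s$ \emph{critical} if $s$ and $s-j$ have different colors for some live node $j$. We prove four claims.
\begin{enumerate}
\item[(i)] An adversary can afford $\rho(s)+1$ crashes in every round within a total of $t-1$, except with probability $1/20$.
\item[(ii)] Some initial configuration is critical.
\item[(iii)] From a critical configuration $s$ before the end, with probability at least $1-2\eta$, at most $\rho(s)+1$ crashes lead to a critical configuration after the next round.
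\item[(iv)] In a critical configuration after round $T$ with at least two live nodes, the outputs disagree with probability at least $1/2$.
\end{enumerate}

For (i), take any strategy that crashes at most $\rho(s)+1$ nodes per round. Let it give up, and crash no further nodes, once the sum of $\rho(s)+1$ over the past and current rounds exceeds $t-1$. This is a legal adversary. Let $s_0,\dots,s_{T-1}$ be the configurations of its execution. Then $\E\sum_r\mu(s_r)$ is the expected number of pairs of a node and a round in which the node composes a message. At most $t$ such pairs are not counted, so this is at most $M+t$. By concavity of the square root,
\[
 \E\sum_{r<T}\bigl(\rho(s_r)+1\bigr)\le T+4\sqrt{T\Lambda(M+t+T\Lambda)}\le10^{-5}t+4\sqrt{3\cdot10^{-5}}\;t\le\frac t{40}.
\]
Since $t\ge2$, Markov's inequality proves (i).

For (ii), suppose that the initial configuration with all inputs $v$ has color $1-v$. By (i), the adversary can preserve this color to the end with probability at least $1-T\eta-1/20=0.94$. A survivor then outputs $1-v$ with conditional probability at least $1/2$, which contradicts the error bound. So the all-$0$ and all-$1$ inputs have different colors. Changing inputs one at a time, we find two initial configurations of different colors that differ only at one node $j$. Removing $j$ from either gives the same configuration, so one of the two is critical.

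For (iii), let $s$ and $s-j$ have different colors. We have $\rho(s-j)\le\rho(s)$. The vector $x_{-j}$, obtained from $x$ by omitting coordinate $j$, has the distribution that belongs to $s-j$, and $(s-j)[x_{-j},F]=s[x,F\cup\{j\}]$. So, with probability at least $1-2\eta$, both colors occur among the configurations $s[x,F]$ with $|F|\le\rho(s)+1$.

In that case, choose such an $F$ for which the color differs from that of $s[x,\emptyset]$. Adding its elements one at a time, we find $F'\subset F$ and $q\in F\setminus F'$ such that $s[x,F']$ and $s[x,F'\cup\{q\}]$ have different colors. If $s[x,F']$ is critical, the adversary moves there.

Otherwise $s[x,F']-q$ has the same color as $s[x,F']$. This configuration arises when, in addition to $F'$, the node $q$ crashes with all its messages delivered. Withhold the messages of $q$ from one live recipient after another, until we arrive at $s[x,F'\cup\{q\}]$. Two consecutive configurations in this sequence have different colors. They differ only in the history of one live node, and they coincide once that node is removed. So one of them is critical, and the adversary reaches it with at most $|F|$ crashes.

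For (iv), the color after round $T$ depends only on the lowest-numbered live node. In a critical configuration, removing this node must therefore change the color. So one of the two lowest-numbered live nodes outputs $1$ with probability $p_1>1/2$, and the other does so with probability $p_2\le1/2$. Their outputs are independent, and they differ with probability $p_1(1-p_2)+p_2(1-p_1)\ge1/2$.

Now start from the configuration of (ii) and apply (iii) in every round, crashing no further nodes if this fails or the budget in (i) runs out. With probability at least $1-2T\eta-1/20=0.93$, the final configuration is critical and at most $t-1\le n-2$ nodes have crashed. By (iv), the protocol errs with probability at least $0.465>1/4$. This contradiction proves the theorem.
\end{proof}

\end{document}
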